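\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\F}{\mathbb{F}_p}

\title{Additive bases and periods of sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nagy, Pach, and Tomon proved a strong form of the weak Additive Basis conjecture of Szegedy: if $B$ is the union of $p$ bases of $\F^n$, then every vector is a linear combination of the elements of $B$ with coefficients from a fixed set of size $2\lfloor\log_2p\rfloor$. We give a half-page proof, which applies finite differences to the group of periods of the set of such combinations.

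The original argument does not reach the stated size for $p=7$, and neither does the short one. We settle this case separately, by showing that for every prime $p$, the union of $2p-2$ bases is an additive basis. This confirms the Additive Basis conjecture of Jaeger, Linial, Payan, and Tarsi.
\end{abstract}

\section{Introduction}

Let $p$ be a prime. A multiset $B\subset\F^n$ is an \emph{additive basis} if each vector of $\F^n$ is the sum of a submultiset of $B$. According to the Additive Basis conjecture of Jaeger, Linial, Payan, and Tarsi \cite{JLPT}, there is a constant $c(p)$ such that any $c(p)$ linear bases together form an additive basis. (Unions are always multiset unions, and repeated vectors count as different elements.) Alon, Linial, and Meshulam \cite{ALM91} showed that $O(p\log n)$ bases are enough. Recently, Yu \cite{Yu} proved the conjecture for $p=3$, with $c(3)=4$.

\subsection{The weak Additive Basis conjecture}

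Szegedy \cite{Sz07} asked for the same conclusion when the coefficients range over $\F^*$ instead of $\{0,1\}$. Building on work of Nagy and Pach \cite{NP21}, Nagy, Pach, and Tomon \cite{NPT21} answered this for $p\geq 5$ with the following theorem.

\begin{theorem}\label{thm:main}
Let $p$ be a prime and $n\geq 1$.
\begin{itemize}
\item[(i)] If $p\geq 5$, then there is a set $A\subset\F$ of size $2\lfloor\log_2p\rfloor$ with the following property. Whenever $B$ is the union of $p$ bases of $\F^n$, each vector of $\F^n$ has the form $\sum_{v\in B}a_vv$ with all $a_v\in A$.
\item[(ii)] If $p\geq 11$ and $B$ is the union of $3$ bases of $\F^n$, then each vector of $\F^n$ has the form $\sum_{v\in B}a_vv$ with all $a_v\neq 0$.
\end{itemize}
\end{theorem}

The proof in \cite{NPT21} extracts from $B$ an irredundant submultiset whose product vanishes in a group ring. It then represents the vectors in the span of this submultiset by repairing one coefficient at a time, and finishes by induction on the dimension. The later paper \cite{NPT22} refines the repairing step in order to study coset covers.

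Our proof does not construct a representation at all. Instead, we consider the set $S$ of all representable vectors and its group of periods $H$, as in Kneser's theorem. If $H\neq\F^n$, then taking differences of the indicator function of $H$ produces a period outside of $H$. Thus the irredundant multisets, the repairing procedure, and the induction are all unnecessary. We keep three ideas from \cite{NP21,NPT21}: the use of balanced sets, the freedom to rescale the vectors, and the subtraction of two points of a support. The vanishing of long products of differences goes back to Olson \cite{O69}. The new proof also gives slightly more: $p-1$ bases suffice in (i), and (ii) holds for $p=7$.

\subsection{The prime 7 and the Additive Basis conjecture}

Part (i) is deduced in \cite{NPT21} from the existence of a balanced set of size $2\lfloor\log_2p\rfloor$, which is Lemma 2.7(i) there. As we explain in Section \ref{sect:differences}, no such set exists for $p=7$. Hence, this one case of (i) is covered neither by the original proof, nor by our short proof. We obtain it from the following much stronger statement, which to our knowledge was open for every $p\geq 5$.

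\begin{theorem}\label{thm:ABC}
For every prime $p$, the union of $2p-2$ bases of $\F^n$ is an additive basis.
\end{theorem}

Sections \ref{sect:differences} and \ref{sect:additive} contain the short proof of Theorem \ref{thm:main}, in every case that the argument of \cite{NPT21} establishes. Section \ref{sect:seven} contains the proof of Theorem \ref{thm:ABC}, and of the remaining case. That section is less elementary, as it uses basic homological algebra, and it is needed only for $p=7$ in (i).

\section{Differences and balanced sets}\label{sect:differences}

For $v\in\F^n$ and $f:\F^n\to\F$, let $\Delta_vf(x)=f(x)-f(x-v)$. The operators $\Delta_v$ commute, and they lower the degree of polynomials. Also, $\Delta_vf=0$ means that $f$ is constant on the lines of direction $v$, so $\Delta_v$ and $\Delta_{bv}$ have the same kernel for $b\in\F^*$. Any factor of a product of differences can be applied last, so we can rescale the factors one by one. That is, for $b_1,\dots,b_j\in\F^*$,
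\begin{equation}\label{eq:scale}
\Delta_{v_j}\cdots\Delta_{v_1}f=0\quad\Longleftrightarrow\quad\Delta_{b_jv_j}\cdots\Delta_{b_1v_1}f=0.
\end{equation}

\begin{definition}
A nonempty set $A\subset\F$ is \emph{$r$-balanced} if for each $a\in A$ there is some $b\in\F^*$ such that $a+ib\in A$ for all integers $|i|\leq r$. We write \emph{balanced} for $1$-balanced.
\end{definition}

Balanced sets of logarithmic size are obtained by repeated halving, see \cite{S76,N09,NP21}. We give a variant of this construction with the exact size that we need. The second part of the lemma is from \cite{NPT21}.

\begin{lemma}\label{lemma:balanced}
Let $p\geq 5$ be a prime.
\begin{itemize}
\item[(i)] If $p\neq 7$, then $\F$ contains a balanced set of size at most $2\lfloor\log_2p\rfloor$.
\item[(ii)] The set $\F^*$ is $(p-3)/2$-balanced.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $k=\lfloor\log_2p\rfloor$ and $m=\lceil p/3\rceil$. Let $C$ consist of $1$, $2$, and those numbers $\lfloor m/2^i\rfloor$, $i\geq0$, that are at least $3$. We have $m<3\cdot2^{k-2}$: this is clear for $p=5$, while for $p\geq 11$ it follows from $3m\leq 2^{k+1}+1<9\cdot 2^{k-2}$. Therefore, $|C|\leq k$.

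Let $A=C\cup(1-C)$, taken modulo $p$. Then $|A|\leq 2k$ and $-1,0,1,2\in A$. By the symmetry $x\mapsto 1-x$, it is enough to write each $c\in C$ as the midpoint of two other elements of $A$. For $c=1$, use $0$ and $2$. For $c=m$, use $1-m$ and $3m-1$, the latter being $0$ or $1$ modulo $p$. For $2\leq c<m$, let $c'$ be the next element of $C$. Then $c'\in\{2c,2c+1\}$ if $c\geq 3$, and $c'\in\{3,4,5\}$ if $c=2$. So we can use $c'$ and $2c-c'\in\{-1,0,1\}$.

(ii) Take $b=2a$. Then $a+ib=(2i+1)a\neq0$ for $|i|\leq(p-3)/2$.
\end{proof}

The exception in (i) is necessary. A balanced set of at most $4$ elements in $\mathbb{F}_7$ contains a $3$-term progression, which we may take to be $\{0,1,2\}$. For $0$ to be a midpoint, the fourth element must be $5$ or $6$. For $2$ to be a midpoint, it must be $3$ or $4$.

\section{Additive bases}\label{sect:additive}

Both parts of Theorem \ref{thm:main} come from the next statement.

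\begin{theorem}\label{thm:period}
Let $A\subset\F$ be $r$-balanced, and let $B$ be the union of $k$ bases of $\F^n$, where $kr\geq p-1$. Then the set $S=\{\sum_{v\in B}a_vv: a_v\in A\}$ is equal to $\F^n$.
\end{theorem}

\begin{proof}
Let $H=\{h:S+h=S\}$, which is a subspace. As $S$ is nonempty, it suffices to show that $H=\F^n$. Suppose that $H$ has codimension $d\geq1$, and let $m=(p-1)d$. Each basis has at least $d$ elements outside of $H$, and $krd\geq m$. So there is a sequence $v_1,\dots,v_m$ of elements of $B$ outside of $H$, in which no element of $B$ is used more than $r$ times. Let $v_{m+1}$ be any vector outside of $H$.

If $H$ is defined by the linear forms $L_1,\dots,L_d$, then its indicator function $1_H=\prod_{i=1}^d(1-L_i^{p-1})$ is a polynomial of degree $m$. Hence, there is a smallest $j\in\{1,\dots,m+1\}$ such that
$$\Delta_{v_j}\cdots\Delta_{v_1}1_H=0.$$
We show that $v_j$ is a period of $S$, which contradicts $v_j\notin H$.

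Let $s=\sum_{v\in B}a_vv$ with all $a_v\in A$. For $v\in B$, choose $b_v\in\F^*$ such that $a_v+ib_v\in A$ for $|i|\leq r$, and set
$$f=\Big(\prod_{i<j}\Delta_{b_{v_i}v_i}\Big)1_H.$$
By \eqref{eq:scale} and the choice of $j$, we have $f\neq 0$ and $\Delta_{v_j}f=0$. So the support of $f$ contains two points whose difference is $v_j$. On the other hand, expanding the product shows that every point of this support lies in $H+\sum_{v\in B}c_vb_vv$ for some integers $0\leq c_v\leq r$. Subtracting, we get $v_j=h+\sum_{v\in B}\epsilon_vb_vv$ with $h\in H$ and $|\epsilon_v|\leq r$. Therefore,
$$s+v_j=h+\sum_{v\in B}(a_v+\epsilon_vb_v)v\in h+S=S.$$
Since $v_j$ does not depend on $s$, and $S$ is finite, this gives $S+v_j=S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, except for $p=7$ in (i)]
For (i), use Theorem \ref{thm:period} with $r=1$ and the set given by Lemma \ref{lemma:balanced}(i). If this set has fewer than $2\lfloor\log_2p\rfloor$ elements, enlarge it afterwards arbitrarily. For (ii), use $A=\F^*$, $r=(p-3)/2$, and $k=3$. Here, $kr\geq p-1$ for $p\geq 7$.
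\end{proof}

\section{The remaining case}\label{sect:seven}

In this section, we prove Theorem \ref{thm:ABC}. Given a multiset $V\subset\F^n$, let
$$Q=\F[y_v:v\in V]/(y_v^2:v\in V)\qquad\text{and}\qquad\ell_j=\sum_{v\in V}v(j)y_v\quad(1\leq j\leq n).$$
As in \cite{ALM91}, our goal is to show that $\ell_1^{p-1}\cdots\ell_n^{p-1}\neq0$. Following Yu \cite{Yu}, we do this by excluding elements of low degree that are annihilated by every $\ell_j$. Yu's induction is specific to $p=3$, and we replace it by the study of one complex. This complex is a variant of Tate's construction \cite{T57}, and localizing it is the method of support varieties \cite{C83,A89}. We use no result of these papers.

Let $R=\F[t_1,\dots,t_n]$, let $\Lambda$ be the exterior algebra over $\F$ on $\xi_1,\dots,\xi_n$, and let $X=X(V)=Q\otimes\Lambda\otimes R$. Let $\iota_j$ be the $Q\otimes R$-linear odd derivation with $\iota_j\xi_k=\delta_{jk}$. Set
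$$\sigma=\sum_j\ell_j\xi_j,\qquad u=\sum_jt_j\ell_j=\sum_{v\in V}\langle v,t\rangle y_v,\qquad\iota=\sum_jt_j\iota_j,\qquad D=\sigma+u^{p-1}\iota,$$
where elements of $X$ act by left multiplication. Then
\begin{equation}\label{eq:relations}
\sigma^2=\iota^2=0,\qquad\sigma\iota_j+\iota_j\sigma=\ell_j,\qquad\sigma\iota+\iota\sigma=u,
\end{equation}
so $D^2=u^p=0$. Up to isomorphism, $(X,D)$ does not depend on the choice of coordinates in $\F^n$, since $\sigma=\sum_vy_v\langle v,\xi\rangle$ and $\iota\langle v,\xi\rangle=\langle v,t\rangle$. We give $X$ two gradings:
\begin{center}
\begin{tabular}{l|ccc}
 & $y_v$ & $\xi_j$ & $t_j$\\ \hline
\emph{weight} & $2$ & $p-2$ & $0$\\
\emph{level} & $0$ & $p$ & $2$
\end{tabular}
\end{center}
The map $D$ is $R$-linear, and it raises both the weight and the level by $p$. Let $H^m(X)$ denote the cohomology in weight $m$. This is an $R$-module, graded by level.

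\begin{definition}
A multiset $V\subset\F^n$ is \emph{sparse} if every subspace $W$ contains at most $2(p-1)\dim W$ elements of $V$.
\end{definition}

\begin{theorem}\label{thm:vanishing}
If $V$ is sparse, then $H^m(X)=0$ for every $m<|V|$.
\end{theorem}

The proof needs three lemmas. The first one is the Clebsch--Gordan rule modulo $p$. For $p=3$, it is Theorem 5 in \cite{Yu}.

\begin{lemma}\label{lemma:chains}
Let $P=\F[z_1,\dots,z_N]/(z_1^2,\dots,z_N^2)$ and $u=z_1+\dots+z_N$. Give each $z_i$ weight $2$, and give $\eta$ weight $p-2$. Then the complex $P\oplus P\eta$ with differential $g\mapsto ug\eta$, $g\eta\mapsto u^{p-1}g$ has no cohomology of weight less than $N$.
\end{lemma}

\begin{proof}
We claim that $P$ has a basis made of chains $g,ug,\dots,u^{k-1}g$, where $g$ is homogeneous, $u^kg=0$, and either $k=p$, or $k<p$ and $2\deg g+k-1=N$. This is clear for $N=0$. Add a new variable $z$, let $u'=u+z$, and consider the span of the $2k$ elements $u^ig$, $zu^ig$ coming from one chain. If $k=p$, then this span has a basis of two $u'$-chains of length $p$, starting at $g$ and $zg$. If $k<p$, let $h=(u-(k-1)z)g$. Then
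$$u'^{\,i+1}g=u^{i+1}g+(i+1)zu^ig\qquad\text{and}\qquad u'^{\,i}h=u^{i+1}g+(i+1-k)zu^ig.$$
Thus $u'^{\,k+1}g=u'^{\,k-1}h=0$, and the two expressions differ by $kzu^ig$. So the $u'$-chains of lengths $k+1$ and $k-1$ starting at $g$ and $h$ form a basis of the span, and they satisfy the degree condition for $N+1$. This proves the claim.

The complex is a direct sum over the chains. A chain of length $p$ contributes no cohomology. A chain of length $k<p$ contributes the classes of $u^{k-1}g$ and $g\eta$, whose weights are $N+k-1$ and $N+p-1-k$.
\end{proof}

\begin{lemma}\label{lemma:cut}
Let $X_r=X/(t_1,\dots,t_r)X$, and suppose that $H^i(X)=0$ for $i<m$. Then $H^i(X_r)=0$ for $i<m-rp$. Moreover, there is an $R$-linear isomorphism
$$H^{m-rp}(X_r)\to\{e\in H^m(X):t_1e=\dots=t_re=0\}$$
which raises the level by $r(p-2)$.
\end{lemma}

\begin{proof}
Multiplication by $t_r$ is injective on $X_{r-1}$, with cokernel $X_r$. This gives the exact sequence
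$$H^i(X_{r-1})\to H^i(X_r)\to H^{i+p}(X_{r-1})\xrightarrow{\,t_r\,}H^{i+p}(X_{r-1}).$$
The middle map is induced by $t_r^{-1}D$, so it raises the level by $p-2$. The lemma follows by induction on $r$.
\end{proof}

The last lemma adapts a standard argument about connections in characteristic $p$, see \cite{K70}.

\begin{lemma}\label{lemma:level}
Let $e$ be a nonzero cohomology class of $X$, homogeneous of level $L$. If $t_1e=\dots=t_ne=0$, then $L\geq2(p-1)n$.
\end{lemma}

\begin{proof}
Let $\partial_j=\partial/\partial t_j$ and $T_j=u^{p-2}\iota\iota_j$. Using \eqref{eq:relations} and $\iota\iota_j\iota=0$, we get
$$\partial_jD-D\partial_j=u^{p-1}\iota_j-u^{p-2}\ell_j\iota=DT_j-T_jD.$$
Hence, $\nabla_j=\partial_j+T_j$ commutes with $D$, and so it acts on the cohomology. It lowers the level by $2$, and $\nabla_jt_k-t_k\nabla_j=\delta_{jk}$. If $t_je'=0$, then $t_j\nabla_j^ie'=-i\nabla_j^{i-1}e'$, so $t_j^{p-1}\nabla_j^{p-1}e'=\pm(p-1)!\,e'$. Applying this for $j=1,\dots,n$ in turn shows that $\nabla_n^{p-1}\cdots\nabla_1^{p-1}e\neq0$. This class has level $L-2(p-1)n$, and levels are nonnegative.
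\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
We use induction on $n$; the base case $n=0$ is included in Case 1 below. Let $m$ be the smallest weight with $H^m(X)\neq0$, if there is one. We have to show that $m\geq|V|$. Choose a maximal subspace $W\subset\F^n$ such that
$$E=\{e\in H^m(X):\langle w,t\rangle e=0\text{ for all }w\in W\}$$
is nonzero. We may assume that $W$ is spanned by the first $r$ unit vectors. Then $H^{m-rp}(X_r)\cong E$ by Lemma \ref{lemma:cut}.

\medskip
\noindent\textbf{Case 1.} $r=n$.

By Lemma \ref{lemma:level}, $E$ has a nonzero homogeneous element of level at least $2(p-1)n$. It corresponds to a nonzero class of $X_n=Q\otimes\Lambda$ of weight $m-np$, and of level at least $2(p-1)n-(p-2)n=pn$. Elements of $Q\otimes\Lambda$ of such a level are multiples of $\xi_1\cdots\xi_n$, so their weight is at least $(p-2)n$. Therefore, $m\geq2(p-1)n\geq|V|$, as $V$ is sparse.

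\medskip
\noindent\textbf{Case 2.} $r<n$.

By the maximality of $W$, each form $\langle v,t\rangle$ with $v\in\F^n\setminus W$ acts injectively on $E$. Let $R'$ be the ring obtained from $R/(t_1,\dots,t_r)$ by inverting these forms, and let $X'=Q\otimes\Lambda\otimes R'$. Localization is exact, so
\begin{equation}\label{eq:nonzero}
H^{m-rp}(X')\neq0.
\end{equation}
From now on, we only use the grading by weight. As $t_n$ is a unit in $R'$, we can pass to the new exterior generators $\eta_n=\xi_n/t_n$ and $\eta_j=\xi_j-t_j\eta_n$ for $j<n$, all of weight $p-2$. They satisfy $\iota\eta_n=1$, $\iota\eta_j=0$ for $j<n$, and $\sigma=\sum_{j<n}\ell_j\eta_j+u\eta_n$.

Let $V_0$ and $V_1$ consist of the elements of $V$ inside and outside of $W$, respectively. For $v\in V_1$, replace the generator $y_v$ by its unit multiple $z_v=\langle v,t\rangle y_v$. Then $u=\sum_{v\in V_1}z_v$ in $X'$, and $D=D_0+D_1+D_2$, where
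$$D_0=\sum_{v\in V_0}\sum_{j\leq r}v(j)y_v\eta_j,\qquad D_1=u\eta_n+u^{p-1}\iota,\qquad D_2=\sum_{v\in V_1}\sum_{j<n}v(j)y_v\eta_j.$$
The complex $(X',D_0+D_1)$ is the tensor product over $\F$ of the following three complexes.
\begin{itemize}
\item The algebra generated by $y_v$ $(v\in V_0)$ and $\eta_1,\dots,\eta_r$, with differential $D_0$. This is isomorphic to $X(V_0)/(t_1,\dots,t_r)X(V_0)$, where $V_0$ is viewed as a sparse multiset of $W\cong\F^r$. By the induction hypothesis and Lemma \ref{lemma:cut}, it has no cohomology of weight less than $|V_0|-rp$.
\item The algebra generated by $z_v$ $(v\in V_1)$ and $\eta_n$, with differential $D_1$. By Lemma \ref{lemma:chains}, it has no cohomology of weight less than $|V_1|$.
\item The algebra generated by $R'$ and $\eta_{r+1},\dots,\eta_{n-1}$, with zero differential. Its weights are nonnegative.
\end{itemize}
By the K\"unneth formula, $D_0+D_1$ is exact in every weight less than $|V|-rp$.

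The same is true for $D$. Indeed, define the \emph{height} of a monomial as the number of its factors among $\eta_1,\dots,\eta_{n-1}$, minus the number of its factors $y_v$ with $v\in V_0$. Then $D_0+D_1$ preserves the height, and $D_2$ raises it by one. If $x\neq 0$ is a $D$-cocycle of weight less than $|V|-rp$, then its component of lowest height is a $(D_0+D_1)$-cocycle. So this component equals $(D_0+D_1)x'$ for some $x'$ of the same height, and $x-Dx'$ only has components of larger height. Heights are bounded, so repeating this step shows that $x$ is a $D$-coboundary.

Comparing with \eqref{eq:nonzero}, we conclude that $m\geq|V|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ABC}]
Let $V$ be the union of $2p-2$ bases. Then $V$ is sparse, and $|V|=2(p-1)n$. Let $f=\ell_1^{\alpha_1}\cdots\ell_n^{\alpha_n}\in Q$ be a nonzero product with $\sum_j\alpha_j$ maximal. As $\ell_j^p=0$, we have $\alpha_j\leq p-1$. By maximality, $\ell_jf=0$ for every $j$, and so $Df=0$. Also, $f$ has level $0$, so it is not a coboundary. By Theorem \ref{thm:vanishing}, its weight $2\sum_j\alpha_j$ is at least $2(p-1)n$. This means that $\ell_1^{p-1}\cdots\ell_n^{p-1}\neq0$ in $Q$.

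Now let $w\in\F^n$, and view the $\ell_j$ as linear polynomials in the variables $y_v$. The polynomial
$$\prod_{j=1}^n\big(1-(\ell_j-w(j))^{p-1}\big)$$
has degree $(p-1)n$, and we have just shown that it contains a multilinear monomial of this degree. This monomial survives the substitutions $y_v^2\mapsto y_v$, so the polynomial is nonzero at some $y\in\{0,1\}^V$. For this $y$, we have $\sum_{v\in V}y_vv=w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i) for $p=7$]
Take two copies of each of six of the seven bases, and apply Theorem \ref{thm:ABC} to these twelve bases. Every vector is then a combination of the elements of $B$ with coefficients in $\{0,1,2\}$, where the seventh basis gets zero coefficients. So $A=\{0,1,2,3\}$ has the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALM91} N. Alon, N. Linial, and R. Meshulam, \emph{Additive bases of vector spaces over prime fields}, J. Combin. Theory Ser. A 57 (1991), 203--210.

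\bibitem{A89} L. L. Avramov, \emph{Modules of finite virtual projective dimension}, Invent. Math. 96 (1989), 71--101.

\bibitem{C83} J. F. Carlson, \emph{The varieties and the cohomology ring of a module}, J. Algebra 85 (1983), 104--143.

\bibitem{JLPT} F. Jaeger, N. Linial, C. Payan, and M. Tarsi, \emph{Group connectivity of graphs---a nonhomogeneous analogue of nowhere-zero flow properties}, J. Combin. Theory Ser. B 56 (1992), 165--182.

\bibitem{K70} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{NP21} J. Nagy and P. P. Pach, \emph{The Alon--Jaeger--Tarsi conjecture via group ring identities}, J. Eur. Math. Soc. (2025), doi:10.4171/JEMS/1640; arXiv:2107.03956.

\bibitem{NPT21} J. Nagy, P. P. Pach, and I. Tomon, \emph{Additive bases, coset covers, and non-vanishing linear maps}, arXiv:2111.13658 (2021).

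\bibitem{NPT22} J. Nagy, P. P. Pach, and I. Tomon, \emph{Irredundant hyperplane covers}, arXiv:2205.03389 (2022).

\bibitem{N09} Z. Nedev, \emph{An algorithm for finding a nearly minimal balanced set in $\mathbb{F}_p$}, Math. Comp. 78 (2009), 2259--2267.

\bibitem{O69} J. E. Olson, \emph{A combinatorial problem on finite abelian groups, I}, J. Number Theory 1 (1969), 8--10.

\bibitem{S76} E. G. Straus, \emph{Differences of residues (mod $p$)}, J. Number Theory 8 (1976), 40--42.

\bibitem{Sz07} B. Szegedy, \emph{Coverings of abelian groups and vector spaces}, J. Combin. Theory Ser. A 114 (2007), 20--34.

\bibitem{T57} J. Tate, \emph{Homology of Noetherian rings and local rings}, Illinois J. Math. 1 (1957), 14--27.

\bibitem{Yu} Y. Yu, \emph{The permanent rank of a matrix (part three): note on the Additive Basis Conjecture}, arXiv:2510.01300 (2025, revised 2026).

\end{thebibliography}

\end{document}
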